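\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amss}
\usepackage[colorlinks]{hyperref}

\newcommand\Defn[1]{\textbf{#1}}
\newcommand\eps{\varepsilon}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\one{\mathbf{1}}
\newcommand\cc{\mathbf{c}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}

\title{An upper bound theorem for Ehrhart $h^*$-polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large the coefficients of an Ehrhart $h^*$-polynomial of
degree $s$ with leading coefficient $k$ can be, for all $s$ above an absolute
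constant. Among lattice polytopes of all dimensions, every coefficient is
maximized by the simplex of Zaks, Perles, and Wills, and the simultaneous
maximizer is unique up to lattice pyramids. In large degree this is the sharp
form of Batyrev's conjecture, proved by Haase--Nill--Payne (2009), and the
counterpart of the inequalities of Scott (1976) and Treutlein (2010). For
polytopes with interior lattice points it proves, in all sufficiently large
dimensions, the coefficientwise upper bound conjecture of Caicedo et al.\
(2026). It also yields the maximum of every combinatorially positive
lattice-invariant valuation.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $P\subset\R^d$ be a $d$-dimensional lattice polytope. By Ehrhart's
theorem~\cite{Ehrhart},
\[
    \sum_{n\ge0}|nP\cap\Z^d|\,z^n \ = \
    \frac{h^*_0+h^*_1z+\dots+h^*_sz^s}{(1-z)^{d+1}}
\]
with $h_0^*=1$ and $h_s^*\neq0$. The numerator is the
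\Defn{$\boldsymbol{h^*}$-polynomial} of $P$ and $s$ is the \Defn{degree} of
$P$. The \Defn{codegree} $r=d+1-s$ is the least positive integer for which $rP$
has an interior lattice point, and the \Defn{leading coefficient} $k=h_s^*$
counts these points. The coefficients add up to the normalized volume
$\Vol(P)=d!\vol(P)$. Stanley~\cite{Stan80,Stan93} proved that they are
nonnegative and monotone under inclusion. Jochemko and Sanyal~\cite{JS}
characterized the valuations that share these two properties. Behind these
results stands the open problem of describing the set of all
$h^*$-polynomials. Nonnegativity bounds this set from below, and here we ask
for the bound from above:
\begin{center}
    \it How large can an $h^*$-polynomial of given degree and leading
    coefficient be?
\end{center}

In degree two the answer is $h_1^*\le3k+3$, with the single exception
$1+7z+z^2$. This is due to Scott~\cite{Scott} for polygons and to
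Treutlein~\cite{Treutlein} in all dimensions. For polytopes with interior
lattice points, that is, for $d=s$, Hensley~\cite{Hensley} showed that the
volume is bounded in terms of $s$ and $k$. His bound was improved
in~\cite{LZ,Pikhurko,AKN20}. Batyrev~\cite{Batyrev} conjectured that there is
such a bound regardless of the dimension, and Haase, Nill, and
Payne~\cite{HNP} proved this.

The largest known examples were found by Zaks, Perles, and Wills~\cite{ZPW}.
Put $u_1=1$ and $u_{j+1}=u_j(u_j+1)$, so that $a_j:=u_j+1$ is the Sylvester
sequence $2,3,7,43,\dots$. The simplex
\[
    S_{s,k} \ := \ \conv\bigl(0,\ a_1e_1,\ \dots,\ a_{s-1}e_{s-1},\
    (k+1)u_se_s\bigr) \ \subset \ \R^s
\]
has degree $s$, leading coefficient $k$, and normalized volume $(k+1)u_s^2$.
Caicedo, Castillo, Juhnke, and Poullot~\cite[Conjecture~1.2]{CCJP} conjecture
that for $s\ge3$ it maximizes \emph{every} $h_i^*$ among the $s$-dimensional
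lattice polytopes with $k$ interior lattice points. For $s=3$ this conjecture
goes back to Balletti and Kasprzyk~\cite{BK}. Our main result proves it for
large $s$ and removes the restriction on the dimension.

\begin{thm*}
    There is an absolute constant $s_0$ with the following property. If $P$ is
    a lattice polytope of any dimension, of degree $s\ge s_0$ and with leading
    coefficient $k$, then
    \[
        h_i^*(P) \ \le \ h_i^*(S_{s,k}) \qquad\text{for all } i.
    \]
    If equality holds for one $i$ with $0<i<s$, then $P$ is a Cayley sum of
    lattice polytopes in $\R^s$ whose Minkowski sum is contained in $S_{s,k}$.
    Equality holds for all $i$ if and only if $P$ is an iterated lattice
    pyramid over $S_{s,k}$.
\end{thm*}

In particular, the optimal bound in Batyrev's conjecture is
$\Vol(P)\le(k+1)u_s^2$ for $s\ge s_0$. We have not computed $s_0$, and we make
no claim about small degrees.

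For $d=s$, the statements about the sum of the coefficients and about $h_1^*$
are classical conjectures originating in~\cite{ZPW,Hensley}. Averkov,
Kr\"umpelmann, and Nill proved the volume bound for simplices with
$k=1$~\cite{AKN15}, and up to a factor $d+1$ for all simplices~\cite{AKN20}.
Dimension three is treated in~\cite{LTTZ}. The theorem contains these two
statements in large dimension, but its point is the passage to all coefficients
and to polytopes without interior lattice points. Neither follows from a volume
bound for $d=s$. Some coefficients are a tiny fraction of the volume, so a
polytope of much smaller volume could still have a larger coefficient.
Moreover, the dimension is not bounded in terms of $s$, even if pyramids are
excluded.

The proof therefore describes all polytopes whose volume is within a factor
$s^{2s}$ of $\Vol(S_{s,k})$. Sections~\ref{sec:cayley} and~\ref{sec:deep}
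provide estimates that depend on the degree but not on the dimension. In
Section~\ref{sec:structure} we use them to show that such a polytope projects
onto a pyramid over a Sylvester simplex, which reduces the theorem to the case
$d=s$. The interior lattice points then lie in a single fiber, a rational
polytope whose volume we bound in Section~\ref{sec:rational}. In
Section~\ref{sec:ubt} we show that either $P\subseteq S_{s,k}$, or $P$ lies in
a lattice polytope whose deficit in volume outweighs its difference in shape
from $S_{s,k}$. Stanley's monotonicity finishes the proof in both cases.

Several tools are borrowed. We use the product-sum inequalities of
Averkov~\cite{Averkov} at a deepest lattice point, as
in~\cite{Pikhurko,AKN20}, and analyze them by Soundararajan's majorization
argument~\cite{Sound}. The passage to fibers of a Cayley projection is
from~\cite{HNP}. Projecting along longest lattice chords is an idea of Kannan
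and Lov\'asz~\cite{KL}, and the reduction of lattice point inequalities to
anti-blocking bodies is due to Freyer and Lucas~\cite{FL}.

\section{Cayley sums and Sylvester simplices}\label{sec:cayley}

We identify polytopes that differ by an affine lattice isomorphism. A
\Defn{lattice projection} of rank $j$ is an affine map $\R^d\to\R^j$ that takes
$\Z^d$ onto $\Z^j$. Fibers over lattice points are measured with respect to
their own lattice, and a point has volume $1$. Relative interior points of the
fiber of a convex body over an interior point of its image are interior points
of the body.

We identify $P$ with $P\times\{1\}$, write $C(P)\subset\R^{d+1}$ for the cone
it spans, and call the last coordinate the \Defn{height}. We write $x\succeq y$
if $x-y\in C(P)$. If $P$ has a lattice projection onto a unimodular simplex
with $N$ vertices, then in suitable coordinates
\[
    C(P) \ = \ \{(\lambda,z)\in\R^N_{\ge0}\times\R^q :
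    z\in\lambda_1P_1+\dots+\lambda_NP_N\}
\]
with lattice polytopes $P_i\subset\R^q$, where $q=d+1-N$ and the height is
$\sum\lambda_i$. In this case $P$ is the \Defn{Cayley sum} of $P_1,\dots,P_N$.
We call the presentation \Defn{maximal} if $N$ is as large as possible. A
maximal presentation remains maximal after projecting along a rational subspace
of $\R^q$.

\begin{prop}\label{prop:mink}
    If $P$ is the Cayley sum of $P_1,\dots,P_N\subset\R^q$, then
    $h_i^*(P)\le h_i^*(P_1+\dots+P_N)$ for all $i$.
\end{prop}
\begin{proof}
    Triangulate $P$ and make the cells half-open with respect to a general
    interior point $y$; see~\cite{KV} and~\cite[Section~3]{JS}. Every lattice
    point of $C(P)$ is then uniquely the sum of a lattice point $p$ in the
    half-open parallelepiped of a cell and a nonnegative integer combination of
    the vertices of that cell. The $h^*$-polynomial of $P$ is
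    $\sum_pz^{\hgt(p)}$.

    Suppose that the cell of $p$ has $q_i+1$ vertices in $P_i$, so that
    $\sum q_i=q$. As $\lambda_i(y)>0$, one of these vertices has a positive
    coefficient in $y$ and hence a coefficient less than $1$ in $p$. Thus
    $\lambda_i(p)\le q_i$. The lattice points of $n\sum P_i$ are those of $C(P)$
    with $\lambda=n\one$, and $p$ accounts for
    $\prod_i\binom{n-\lambda_i(p)+q_i}{q_i}$ of them. This is the Ehrhart
    function of the product of standard simplices
    $\Delta_{q_1}\times\dots\times\Delta_{q_N}$, made half-open with respect to
    a point near the origin with $\lambda_i(p)$ negative coordinates in the
    $i$-th factor. Extend $\Delta_q$ to a triangulation of this product. All
    half-open cells have nonnegative $h^*$-polynomials, and that of $\Delta_q$
    is $z^{\hgt(p)}$.
\end{proof}

Next we need a covering version of the Cayley decomposition theorem of Haase,
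Nill, and Payne. As in~\cite{HNP}, we collect vertices greedily according to
their coordinates with respect to a simplex.

\begin{lem}\label{lem:cover}
    Let $P$ be a $d$-dimensional maximal Cayley sum of polytopes in $\R^q$, and
    let $y\in C(P)$ satisfy $0<\lambda_i(y)\le\frac1{16}$ for all $i$. Then
    there is a lattice point $x\succeq y$ of height at most $d+1-\frac q8$. In
    particular, $q\le8s$.
\end{lem}
\begin{proof}
    Choose a basis $v_0,\dots,v_d$ of $\R^{d+1}$ among the vertices and write
    $w=\sum w(j)v_j$. Let $Z_0$ be the set of those $j$ for which $w(j)\notin\Z$
    for some lattice point $w$. Start with $Z=Z_0$. As long as there is a vertex
    $w_l$ such that $(w_l(j))_{j\notin Z}$ is neither zero nor a standard basis
    vector, add the support $Z_l$ of this vector to $Z$. In the end the
    coordinates outside $Z$ project $P$ onto a unimodular simplex. Hence
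    $|Z|\ge q$ by maximality.

    For a lattice point $g$ and numbers $\tau_l\in[0,1]$, let $\gamma_j$ be the
    fractional part of $g(j)-y(j)-\sum_l\tau_lw_l(j)$. Then
    $x=y+\sum\tau_lw_l+\sum\gamma_jv_j$ is a lattice point. For $j\in Z_l$ and
    $l\ge1$, the number $\gamma_j$ depends only on $\tau_l,\tau_{l+1},\dots$. We
    choose the $\tau_l$ in decreasing order of $l$ such that
    \[
        \tau_l+\sum_{j\in Z_l}\gamma_j \ \le \ \tfrac34|Z_l|.
    \]
    For $|Z_l|\ge2$ this is possible because the left side has mean
    $\frac12(1+|Z_l|)$ over $\tau_l\in[0,1]$. For $Z_l=\{j\}$, the integer
    $w_l(j)$ is at least $2$ or at most $-1$. Then either some
    $\tau_l\le\frac12$ gives $\gamma_j=0$, or $\tau_l=0$ gives
    $\gamma_j\le\frac12$. Finally let $g$ run through
    $\Z^{d+1}/\sum\Z v_j$. For $j\in Z_0$, the number $\gamma_j$ runs through a
    coset of a nontrivial subgroup of $\R/\Z$ and has mean at most $\frac34$. So
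    we can also achieve $\sum_{j\in Z_0}\gamma_j\le\frac34|Z_0|$.

    All but at most $q+|Z|\le 2|Z|$ of the summands $P_i$ contain exactly one
    $v_j$, with $j\notin Z$. For these $y(j)=\lambda_i(y)$ and
    $\lambda_i(y)+\gamma_j=1$. Therefore
    \[
        \hgt(x) \ \le \ (d+1-|Z|)+\tfrac34|Z|+\tfrac2{16}|Z|
        \ \le \ d+1-\tfrac q8.
    \]
    If $y$ is an interior point, then so is $x$, which gives
    $r\le d+1-\frac q8$.
\end{proof}

\subsection{Sylvester simplices}
Put $a_j=u_j=1$ for $j\le0$. For $t\ge0$ we have $a_1\cdots a_t=u_{t+1}$ and
$\sum_{j=1}^t1/a_j=1-1/u_{t+1}$. Also $a_t\ge2^{2^{t-2}}$ for $t\ge1$. Define
\[
    T_{r,t} \ := \ \conv(0,\ a_je_j : 2-r\le j\le t) \ \subset \ \R^{r-1+t}.
\]
This is an $(r-1)$-fold lattice pyramid over the \Defn{Sylvester simplex}
$T_t:=T_{1,t}$, whose only interior lattice point is $\one$. The cone
$C(T_{r,t})$ consists of all $(y,h)$ with $y\ge0$ and
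\[
    G(y,h) \ := \ u_{t+1}\Bigl(h-\sum_j\frac{y_j}{a_j}\Bigr) \ \ge \ 0.
\]
The vectors $(a_je_j,1)$ and $(\one,r)$ have determinant $G(\one,r)=1$. So they
form a lattice basis, and $G$ is the coefficient of $(\one,r)$ in this basis.

\begin{lem}\label{lem:lower}
    Let $0<i<s$ and $n=\min(i,s-i)$. Then
    \[
        h_i^*(S_{s,k}) \ \ge \ \frac{(2n/e)^s}{4s\cdot s!}\,\Vol(S_{s,k}).
    \]
\end{lem}
\begin{proof}
    Let $b_je_j$ be the nonzero vertices of $S_{s,k}$. Counting lattice points
    in the fundamental parallelepiped shows that $h_i^*/\Vol$ is the probability
    of $i-1<\sum y_j/b_j\le i$, where the $y_j\in\{0,\dots,b_j-1\}$ are
    independent and uniform. For $j\ge2$ write $y_j=\lfloor b_j\xi_j\rfloor$
    with $\xi_j$ uniform in $[0,1)$, and put $U=\sum_{j\ge2}\xi_j$. Then
    $U-\frac12<\sum_{j\ge2}y_j/b_j\le U$. If $i=n$, the event therefore occurs
    when $y_1=0$ and $U\in[n-\frac12,n]$. If $i=s-n$, it occurs when $y_1=1$ and
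    $s-1-U\in[n-\frac12,n]$.

    The density of $U$ is symmetric and unimodal with mode
    $\frac{s-1}2\ge n-\frac12$. So in both cases the probability is at least
    $\frac14\Pr(n-1\le U\le n)=\frac14A(s-1,n)/(s-1)!$, where the Eulerian
    number $A(l,n)$ counts permutations of $l$ letters with $n-1$ descents. We
    have $A(l+1,n)\ge nA(l,n)$, and the central number $A(2n-1,n)$ is at least
    $(2n-2)!$. Hence $A(s-1,n)\ge n^{s-2n}(2n-2)!\ge(2n/e)^s/s^2$.
\end{proof}

\section{Deep lattice points}\label{sec:deep}

We will use two standard facts on majorization. Let
$\beta_1\ge\dots\ge\beta_n>0$ and $\alpha_1,\dots,\alpha_n>0$.
\begin{itemize}
    \item[(M1)] If $\sum_{j\le i}\beta_j\le\sum_{j\le i}\alpha_j$ for all $i$,
        with equality for $i=n$, then $\prod\beta_j\ge\prod\alpha_j$.
    \item[(M2)] If $\prod_{j\le i}\beta_j\le\prod_{j\le i}\alpha_j$ for all $i$,
        then $\sum\beta_j\le\sum\alpha_j$.
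\end{itemize}
Both follow from $\beta_j\log(\alpha_j/\beta_j)\le\alpha_j-\beta_j$ by summation
by parts.

Fix $r\ge1$. A \Defn{center} of a lattice polytope $Q$ is an interior lattice
point of $C(Q)$ of height $r$, and the \Defn{level} of $Q$ is $\dim Q+1-r$. If
$r$ is the codegree of $Q$, then the level is the degree. The level of a
projection of $Q$ may be negative.

\begin{lem}\label{lem:deep}
    Let $Q$ be a lattice polytope of level $\sigma$ that has a center, and let
    $c\in Q$.
    \begin{itemize}
        \item[\rm(i)] Some center satisfies $x\succeq c/u_{\sigma+1}$.
        \item[\rm(ii)] Suppose that $\sigma$ is sufficiently large and that no
        center satisfies $x\succeq e^{\sigma^2}c/u_{\sigma+1}$. Then there are
        $c'\in Q$, vertices $v_{2-r},\dots,v_\sigma$, and a center
        $x=\sum_j\beta_jv_j+\rho_\sigma c'$ with positive coefficients, such
        that $x$ and the $v_j$ span $\R^{r+\sigma}$ and, with
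        $\rho_i=r-\sum_{j\le i}\beta_j$,
        \[
            \sum_{j<\sigma/2}\Bigl|\beta_j-\frac1{a_j}\Bigr| \ \le \
            2^{-\sigma/5},\qquad
            \rho_i \ \le \ \frac{\rho_{i-1}}{\sqrt{a_i}}
            \quad\text{for } 1\le i\le\sigma.
        \]
    \end{itemize}
\end{lem}
\begin{proof}
    There are finitely many centers, so we may replace $c$ by a nearby general
    interior point. Choose a center $x$ with $x\succeq\eps c$ and $\eps$
    maximal. Then $x=\sum\beta_jv_j+\eps c$, where the $v_j$ are $\dim Q$
    independent vertices of a facet, $\beta_{2-r}\ge\dots\ge\beta_\sigma>0$, and
    $\eps=\rho_\sigma$. All $\beta_j$ are at most $1$. Otherwise $x-v_j+w$, for
    a vertex $w$ off the facet, would be a center allowing a larger $\eps$. This
    proves (i) for $\sigma\le0$.

    We claim that $\prod_{j\le i}\beta_j\le\rho_i$. The vectors
    $(m_j-m\beta_j)_{j\le i}$, where $m,m_j\in\Z$ and $\sum m_j=mr$, form a
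    lattice of determinant $\rho_i$. If the claim fails, Minkowski's theorem
    gives a nonzero vector with $|m_j-m\beta_j|<\beta_j$ for all $j\le i$. Here
    $m\neq0$, say $m\ge1$. Then $(m+1)x-\sum m_jv_j$ is a center
    $\succeq2\eps c$, a contradiction.

    Put $\Delta_i=\sum_{j\le i}(1/a_j-\beta_j)$. Then $\Delta_i\ge0$ for $i\le0$,
    and $\Delta_i=\rho_i-1/u_{i+1}$ for $i\ge0$. Let $i\ge1$ and assume that
    $\Delta_j\ge0$ for all $j<i$. If $\Delta_i<0$, then (M1), applied to the
    numbers $1/a_j$ for $j<i$ and $1/a_i-\Delta_i$, gives
    $\prod_{j\le i}\beta_j>1/u_{i+1}>\rho_i$. Hence all $\Delta_i\ge0$, which
    proves (i).

    For (ii), put $L_i=\log(u_{i+1}\rho_i)=\log(1+u_{i+1}\Delta_i)$, so that
    $L_\sigma\le\sigma^2$. Suppose that $a_i\Delta_i<1$. Put $\delta_i=\Delta_i$
    and $\delta_j=0$ for $j<0$, and choose $\delta_j\in[0,\Delta_j]$ with
    $a_j\delta_j<1$ for $0\le j<i$. Apply (M1) to
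    $\alpha_j=1/a_j+\delta_{j-1}-\delta_j$. Since
    $a_j\alpha_j\ge(1+a_j\delta_{j-1})(1-a_j\delta_j)$, we obtain
    \begin{equation}\label{eqn:stab}
        (1-a_i\Delta_i)\prod_{0\le j<i}(1+a_{j+1}\delta_j)(1-a_j\delta_j)
        \ \le \ e^{L_i}.
    \end{equation}
    Let $i\ge\sigma/3$ and $L_i\le2\sigma^2$. Take
    $\delta_j=\min(\Delta_j,e^{3\sigma^2}/u_{j+1})$ for $j=i-1,i-2$ and
    $\delta_j=0$ for $j<i-2$. All products $a_j\delta_j$ are at most
    $e^{3\sigma^2}/u_{i-2}$, which is doubly exponentially small.
    So~\eqref{eqn:stab} yields $L_{i-1}+L_{i-2}\le L_i+2^{-\sigma}$. By downward
    induction this holds for all $i\ge\sigma/3$. Using it twice gives
    $2L_{i-2}\le L_i+2^{1-\sigma}$, and hence $L_h=O(\sigma^22^{-\sigma/4})$ for
    $h=\lceil\sigma/2\rceil$.

    Now take $i=h$ and a single $j$ with $0\le j<h$. Put
    $\delta_j=\delta/a_{j+1}$, where $\delta=\min(a_{j+1}\Delta_j,\frac14)$. The
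    corresponding factor in~\eqref{eqn:stab} is at least
    $(1+\delta)(1-\frac23\delta)\ge1+\frac\delta6$. Thus
    $a_{j+1}\Delta_j=O(\sigma^22^{-\sigma/4})$. The first assertion follows,
    because the sum in question is at most $2(\Delta_0+\dots+\Delta_{h-1})$. The
    second follows from $\rho_i/\rho_{i-1}\le e^{L_i}/a_i$.
\end{proof}

A Cayley sum can have arbitrarily many summands. The next lemma finds a center
that is deep in all of them at once.

\begin{lem}\label{lem:summands}
    Let $Q$ be a Cayley sum of $Q_1,\dots,Q_N\subset\R^q$ that has a center, and
    let $\cc=(\one,b)\in C(Q)$. There are a lattice polytope $Q'\subseteq Q$ of
    the same dimension that has a center, and a point $c\in Q'$, with the
    following property. If $x$ is a center of $Q'$ and $x-\eps c\in C(Q')$ with
    $0<\eps\le1$, then $x\succeq\eps\cc/(4q+1)$.
\end{lem}
\begin{proof}
    Let $(\lambda,z)$ be a center. By the Shapley--Folkman lemma,
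    $b=\sum b_i$ and $z=\sum\lambda_iw_i$ with $b_i,w_i\in Q_i$, where all but
    $q$ of the $b_i$ and all but $q$ of the $w_i$ are vertices. The sets
    $Q_i-w_i$ together span $\R^q$ positively, and by Steinitz's theorem $2q$ of
    them suffice. Let $J$ be a nonempty set of at most $4q+1$ indices containing
    all indices singled out so far. Let $Q'$ arise from $Q$ by replacing $Q_i$
    with $\{b_i\}$ for $i\notin J$. It has the center
    $(\lambda,z+\sum_{i\notin J}\lambda_i(b_i-w_i))$. Put
    $c=\frac1{|J|}\sum_{i\in J}(e_i,b_i)$. For $i\notin J$ we have
    $\lambda_i(x-\eps c)\ge1$. Hence
    $x\succeq\eps c+\sum_{i\notin J}(e_i,b_i)\succeq\eps\cc/|J|$.
\end{proof}

\section{Polytopes of almost maximal volume}\label{sec:structure}

We call a lattice polytope of degree $s$ with leading coefficient $k$
\Defn{large} if
\[
    \Vol(P) \ \ge \ s^{-2s}\Vol(S_{s,k}).
\]
By Lemma~\ref{lem:lower}, only large polytopes can compete with $S_{s,k}$.

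\begin{thm}\label{thm:structure}
    Fix $t\ge3$. If $s$ is sufficiently large in terms of $t$, then every large
    lattice polytope $P$ of degree $s$ and codegree $r$ has a lattice projection
    onto $T_{r,t}$.
\end{thm}

\begin{proof}
Write $P$ as a maximal Cayley sum of polytopes $P_i\subset\R^q$. There are at
most $r$ summands, so $s\le q\le8s$ by Lemma~\ref{lem:cover}. Let $b$ be the
centroid of $M=\sum P_i$, and put $\cc=(\one,b)$ and $D=M-M$. Then
$D\subseteq(q+1)(M-b)$. Put $\kappa=s^4\ge q(q+1)(4q+1)$ and
$X=s^{2s}q!\,\kappa^q=e^{O(s\log s)}$.

\smallskip
\emph{Step 1: Successive minima.}
Let $\ell_{s-q+1}\le\dots\le\ell_s$ be the reciprocals of the successive minima
of $D$, with independent lattice vectors $z_j$ such that $\ell_jz_j\in D$.
Proposition~\ref{prop:mink} and Minkowski's second theorem give
$\Vol(P)\le\Vol(M)\le q!\prod\ell_j$. Let $P^\sigma$ be the projection of $P$
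along the span of $z_{\sigma+1},\dots,z_s$. It has level $\sigma$, and it has a
center.

Suppose that $P^\sigma$ has a center $x\succeq\eps\cc$. The fiber of $C(P)$ over
$x$ then contains a translate of the parallelepiped
$\sum_{j>\sigma}\frac{\eps\ell_j}{q(q+1)}[-z_j,z_j]$. Counting its relative
interior lattice points gives
\begin{equation}\label{eqn:lift}
    \eps\ell_{\sigma+1}\ge q(q+1) \quad\Longrightarrow\quad
    k \ \ge \ \prod_{j>\sigma}\frac{\eps\ell_j}{q(q+1)}.
\end{equation}
By Lemmas~\ref{lem:deep}(i) and~\ref{lem:summands} we can always take
$\eps=1/((4q+1)u_{\sigma+1})$. So $\ell_{\sigma+1}\ge\kappa u_{\sigma+1}$ implies
$\prod_{j>\sigma}\ell_j\le k(\kappa u_{\sigma+1})^{s-\sigma}$. If this happened
for some $\sigma\le s-2$, then the least such $\sigma$ would give
\[
    \prod_j\ell_j \ \le \ k\kappa^qu_{\sigma+1}^{s-\sigma+1}
    \ \le \ k\kappa^qu_s^{3/2},
\]
and $P$ would not be large. Hence $\ell_j<\kappa u_j$ for $j<s$, and
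$\ell_s\le\kappa ku_s$. As $P$ is large, it follows that
\begin{equation}\label{eqn:minima}
    \ell_j \ \ge \ u_j/X \quad\text{for all } j,\qquad
    \ell_s \ \ge \ ku_s/X.
\end{equation}

\smallskip
\emph{Step 2: A small projection.}
From now on let $\sigma\ge0$ be minimal with
$\ell_{\sigma+1}\ge\kappa^{\sigma+2}$, and put $\bar P=P^\sigma$.
By~\eqref{eqn:minima} we have $\sigma=O(\log s)$. Moreover,~\eqref{eqn:lift}
and~\eqref{eqn:minima} show that
\begin{equation}\label{eqn:shallow}
    \bar P \text{ has no center } \succeq \cc/s.
\end{equation}
The polytope $\bar P$ is a maximal Cayley sum in $\R^{\bar q}$, where
$\bar q=q-s+\sigma$. Lemma~\ref{lem:cover} with $y=\cc/16$
and~\eqref{eqn:shallow} give $\bar q<8\sigma$. Consider the norm with unit ball
$D$. A nonzero vector in $\Z^{\bar q}$ of quotient norm $\nu$ lifts to a lattice
vector of norm at most $\nu+q/(2\ell_{\sigma+1})$. The norm of this lift is at
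least $1/\ell_\sigma>\kappa^{-\sigma-1}$. So $\nu\ge\frac12\kappa^{-\sigma-1}$,
and Proposition~\ref{prop:mink} and Minkowski's theorem yield
\[
    V \ := \ \Vol(\bar P) \ \le \ \bar q!\,(2\kappa^{\sigma+1})^{\bar q}
    \ = \ \exp(O(\log^3s)).
\]
Call a primitive integral linear form $g$ \emph{basic} if its kernel is spanned
by lattice points of $\bar P$. Basic forms separate points and satisfy
$|g|\le V$ on $\bar P$.

\smallskip
\emph{Step 3: A Sylvester simplex in $\bar P$.}
Apply Lemma~\ref{lem:summands} to $P^{s-1}$. By~\eqref{eqn:lift}
and~\eqref{eqn:minima}, the resulting pair $Q',c$ satisfies the hypothesis of
Lemma~\ref{lem:deep}(ii). Project the conclusion to $\bar P$. We get a center
$x=\sum_j\beta_jv_j+\rho_{s-1}c'$ of $\bar P$, where the $v_j$ are lattice points
of $\bar P$ that together with $x$ span the ambient space.

Let $n>t$ be minimal with $u_{n+1}\ge100V^2$, so that
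$u_{n+1}=\exp(O(\log^3s))$. The lattice vector
\[
    u_{n+1}\Bigl(x-\sum_{j\le n}\frac{v_j}{a_j}\Bigr)-v_{n+1}
\]
is a linear combination of points of $\bar P$. The absolute values of the
coefficients add up to at most $3u_{n+1}2^{-(s-1)/5}+2/a_{n+1}<1/V$. So every
basic form vanishes on this vector, and it is zero. Put $v=v_{n+1}$. It follows
that there is an integral linear map $\varphi\colon C(T_{r,n})\to C(\bar P)$ with
\[
    (a_je_j,1)\mapsto v_j,\qquad(\one,r)\mapsto x,\qquad(0,1)\mapsto v.
\]
The image of $\varphi$ spans the ambient space. Otherwise let $i>n+1$ be minimal
such that $v_i$ is not in the span, and choose a basic form $g$ that vanishes on
the image but not at $v_i$. Then $g(x)=0$ gives $\beta_i\le V\rho_i$. So
$\sqrt{a_i}\le\rho_{i-1}/\rho_i\le V+1$, contrary to the choice of $n$.

For $t<j\le n$, consider the lattice vector $f_j=\varphi(e_j,0)=(v_j-v)/a_j$. Its
$\lambda$-coordinates are integers of absolute value at most $1/a_j$, so they
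vanish. Let $Q$ be the projection of $\bar P$ along the span of the $f_j$. It is
a maximal Cayley sum of polytopes $Q_i\subset\R^{q'}$. The map $\varphi$ induces
an integral linear map $\psi\colon C(T_{r,t})\to C(Q)$ that is surjective on
linear spans. In particular, $Q$ has level at most $t$.

\smallskip
\emph{Step 4: The map $\psi$ is an isomorphism.}
Put $u=u_{t+1}$. Since $\sum_{j>t}1/a_j\le1/u$, the zonotope
$v/u+\sum_j[0,f_j]$ lies in $C(\bar P)$. Every translate of $\sum_j[0,f_j]$ in
the fiber over a lattice point contains a lattice point. So a center
$\succeq v/u+\cc/s$ of $Q$ would lift to a center $\succeq\cc/s$ of $\bar P$.
By~\eqref{eqn:shallow},
\begin{equation}\label{eqn:shallow2}
    Q \text{ has no center } \succeq v/u+\cc/s.
\end{equation}
Lemma~\ref{lem:cover} with $y=(v+\cc)/32$ now shows that $q'<8t$. We deduce that
\begin{equation}\label{eqn:shallow3}
    Q \text{ has no center } \succeq \bigl(1+\tfrac1{2a_t}\bigr)v/u.
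\end{equation}
For this we use Pikhurko's theorem~\cite[Theorem~4]{Pikhurko}: if a lattice
polytope $M'\subset\R^{q'}$ has an interior point in $z+H\Z^{q'}$, where
$z\in\Z^{q'}$, then it has one, say $z'$, with $z'-M'\subseteq C(M'-z')$. Here
$C$ depends only on $q'$ and the integer $H\ge1$. Suppose that $p=(\lambda,z)$
violates~\eqref{eqn:shallow3}, and take $M'=\sum\lambda_iQ_i$ and $H=2a_t+1$.
Then $(\lambda,z')\succeq\cc/(C+1)$. Therefore
$(1-\frac1H)p+\frac1H(\lambda,z')$ is a center
$\succeq v/u+\cc/(H(C+1))$. For large $s$ this contradicts~\eqref{eqn:shallow2}.

Note that $\psi(p)\succeq G(p)v/u$ for all $p\in C(T_{r,t})$. Suppose that
$\psi(y,0)$ is a lattice vector for a nonintegral $y$. Reducing $y$ or $-y$
modulo integers, we may assume that all $y_j\in(0,1]$ and some $y_j\le\frac12$.
Then $\psi(y,r)$ is a center and $G(y,r)\ge1+\frac u{2a_t}$, contrary
to~\eqref{eqn:shallow3}. So $\psi$ is an isomorphism of lattices, and we may
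regard $T_{r,t}$ as a subset of $Q$.

The point $(\one-e_j,r)$ lies in the relative interior of the facet $y_j=0$ of
$C(T_{r,t})$ and has $G\ge2$. By~\eqref{eqn:shallow3} it is not interior to
$C(Q)$. Hence $y_j\ge0$ on $Q$ for all $j$. Finally, suppose that a vertex
$w=(y,1)$ of $Q$ has $G(w)=-g\le-1$. Then $0\le y_j\le a_j(1+g/u)\le2a_tg$. So
$(\one,r)-w/(2a_tg)$ lies in $C(T_{r,t})$ and has $G=1+\frac1{2a_t}$. Thus the
center $(\one,r)$ violates~\eqref{eqn:shallow3}. We conclude that $Q=T_{r,t}$.
\end{proof}

\section{Volume bounds for rational polytopes}\label{sec:rational}

Call a polytope \Defn{$\boldsymbol u$-rational} if for each vertex $v$ there is
a positive integer $n\le u$ such that $nv$ is integral. No common denominator is
required. The property is inherited by lattice projections. Let $L\subset\R^j$
be a convex body with centroid $b$. The \Defn{spread} of an interior point $x$
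is the least $R$ such that $(j+1)f(b)\le Rf(x)$ for all concave $f\ge0$ on $L$.

\begin{lem}\label{lem:spread}
    Let $x$ be an interior lattice point of $L\subset\R^j$ with spread $R$.
    \begin{itemize}
        \item[\rm(i)] If a convex body $K\subset\R^{j+i}$ has a lattice
        projection onto $L$ with fiber $K_x$ over $x$, then
        $\Vol(K)\le\Vol(L)R^i\Vol(K_x)$.
        \item[\rm(ii)] If $L$ is $u$-rational, then $R\le u^j\Vol(L)$.
    \end{itemize}
\end{lem}
\begin{proof}
    (i) The function $f(y)=\vol(K_y)^{1/i}$ is concave by Brunn's theorem.
    Berwald's inequality~\cite{Berwald}, followed by Jensen's, gives
    \[
        \binom{j+i}{i}\frac1{\vol(L)}\int_Lf^i \ \le \
        \Bigl(\frac{j+1}{\vol(L)}\int_Lf\Bigr)^i \ \le \
        \bigl((j+1)f(b)\bigr)^i \ \le \ R^if(x)^i.
    \]

    (ii) Let $j\ge1$. By passing to a tangent at $x$ and using the Farkas lemma,
    it suffices to consider affine $f$ that vanish on a facet $F$ and have
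    $f(x)=1$. We have $\Vol(\conv(x,F))\ge u^{-j}$. So a pyramid $L'$ over $F$,
    on the same side and of the same volume as $L$, has $f\le u^j\Vol(L)$ at its
    apex. By Brunn's theorem, the slices of $L$ parallel to $F$ are at least as
    large as those of $L'$ up to some height and at most as large beyond it.
    Hence $f(b)$ is at most the mean of $f$ on $L'$, which is at most
    $u^j\Vol(L)/(j+1)$.
\end{proof}

For real $u\ge8$ put $u^{(0)}=u$ and $u^{(j+1)}=u^{(j)}(u^{(j)}+1)$, and define
\[
    \tau_j(u) \ := \ \frac{u^{(j)}}{u^{j+1}},\qquad
    \theta_m(u) \ := \ \frac{(u^{(m-1)})^2}{u^{m+1}}.
\]
The derivative of $\log u^{(j)}$ with respect to $\log u$ is
$\prod_{i<j}(2-1/(u^{(i)}+1))$, which lies between $0.9\cdot2^j$ and $2^j$. So
for $8\le v\le u$ and $m\ge2$,
\begin{equation}\label{eqn:growth}
    \Bigl(\frac vu\Bigr)^{2^j}\le\frac{v^{(j)}}{u^{(j)}}\le
    \Bigl(\frac vu\Bigr)^{0.9\cdot2^j},\qquad
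    \max\Bigl(\frac{\tau_m(v)}{\tau_m(u)},\frac{\theta_m(v)}{\theta_m(u)}\Bigr)
    \le\Bigl(\frac vu\Bigr)^{2^m/8}.
\end{equation}

\begin{prop}\label{prop:convex}
    Let $u\ge8$ and $k\ge1$. Let $K\subset\R^m$ be a convex body with at most
    $k$ interior lattice points. If every lattice projection of $K$ of rank $j$,
    $0<j<m$, has normalized volume at least $\tau_j(u)$, then
    $\Vol(K)\le(k+1)\theta_m(u)$.
\end{prop}
\begin{proof}
    Write $\tau_j=\tau_j(u)$ and $\gamma_j=\tau_j/\tau_{j-1}=(u^{(j-1)}+1)/u$.
    Since $2\theta_m(u)\ge\tau_m$, we may assume $\Vol(K)\ge\tau_m$.

    Choose a lattice basis $e_m,\dots,e_1$ as follows. Let $K_j$ be the
    projection of $K$ along $e_{j+1},\dots,e_m$. The image of $e_j$ is a nonzero
    lattice vector with $\ell_je_j\in K_j-K_j$ and $\ell_j$ maximal. Lifting
    $e_{j-1}$ shows that $1/\ell_j\le1/\ell_{j-1}+1/(2\ell_j)$, that is,
    $\ell_{j-1}\le2\ell_j$.

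    \emph{Shaking} in direction $e_j$ slides every chord parallel to $e_j$ until
    its lower end lies on $\{y_j=0\}$; cf.~\cite{FL}. This preserves convexity
    and volume. It does not increase the number of interior lattice points,
    because an open interval of given length contains the fewest integers when
    it starts at an integer. Shake $K$ in the directions $e_m,\dots,e_1$, in
    this order. The result $A\subset\R^m_{\ge0}$ is anti-blocking: with a point
    $y$ it contains all $y'$ with $0\le y'\le y$. Let $A_I=A\cap\R^I$. Since
    $A_{[j]}$ arises by shaking $K_j$, we have $\Vol(A_{[j]})\ge\tau_j$ and
    $A_{\{j\}}=[0,\ell_je_j]$.

    We claim that $\Vol(A_I)\ge\tau_{|I|}$ for all $I$. Let $I$ be a minimal
    counterexample, $i=|I|$, and $n=\max I$, so that $n>i$. From
    $\Vol(A_I)\ge\ell_j\Vol(A_{I\setminus j})$ we get $\ell_j<\gamma_i$ for
    $j\in I$. So the $l$-th largest element $j$ of $[n]\setminus I$ has
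    $\ell_j<2^l\gamma_i$, and
    \[
        \frac{\tau_n}{n!} \ \le \ \vol(A_{[n]}) \ \le \
        \vol(A_I)\prod_{j\in[n]\setminus I}\ell_j \ < \
        \frac{\tau_i}{i!}\prod_{l=1}^{n-i}2^l\gamma_i.
    \]
    But $\gamma_{j+1}/\gamma_j\ge u^{(j-1)}\ge4j$ implies
    $\gamma_{i+l}\ge(i+l)2^l\gamma_i$. This contradiction proves the claim.

    If $\nu\ge0$ and $\langle\nu,y\rangle\le1$ on $A$, then the claim gives
    $\prod_{j\in I}\nu_j\le1/\tau_{|I|}$ for all $I$. By (M2),
    \begin{equation}\label{eqn:sums}
        \sum_{j\in I}\nu_j \ \le \ \sum_{j=1}^{|I|}\frac1{\gamma_j}
        \ = \ 1-\frac u{u^{(|I|)}}.
    \end{equation}
    In particular $\one$ is an interior point of $A$. Let $z$ maximize
    $\prod z_j$ among the points $z\ge\one$ of $A$, and let $l\ge1$ be the number
    of coordinates $z_j>1$. By the Karush--Kuhn--Tucker conditions there is a
    $\nu$ as above such that the numbers $\beta_j=\nu_jz_j$ are positive, add up
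    to $1$, and take their minimum at each of these $l$ coordinates. Put
    $U=u^{(m-l)}$. By~\eqref{eqn:sums}, we can apply (M1) to the sorted
    $\beta_j$ and the sequence
    $\frac1{\gamma_1},\dots,\frac1{\gamma_{m-l}},\frac u{lU},\dots,\frac u{lU}$.
    This yields
    \[
        \Vol(A) \ \le \ \prod_j\frac{z_j}{\beta_j} \ \le \
        \frac{l^lU^{l+1}}{u^{m+1}}\prod_jz_j.
    \]
    The box $[\one,z]$ contains at least $\prod_{z_j>1}(\lceil z_j\rceil-1)$
    interior lattice points of $A$. Since $(n+1)(n'+1)\le2(nn'+1)$ for
    $n,n'\ge1$, we get $\prod z_j\le2^{l-1}(k+1)$. It remains to note that
    $2^{l-1}l^lU^{l+1}\le U^{2^l}\le(u^{(m-1)})^2$ for $U\ge8$.
\end{proof}

For rational polytopes the hypothesis on projections can be dropped.

\begin{prop}\label{prop:rational}
    Let $u\ge1$ and let $K\subset\R^m$ be a $u$-rational polytope with $k\ge1$
    interior lattice points. Let $L$ be a lattice projection of $K$ of rank $j$,
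    $0\le j<m$, with an interior lattice point $x$ of spread $R$. If $v\ge8$ and
    $v^2\ge u^{j+2}\Vol(L)R$, then
    \[
        u^{m+1}\Vol(K) \ \le \ (k+1)\bigl(v^{(m-j-1)}\bigr)^2.
    \]
    The condition on $v^2$ holds if $v\ge u^{j+1}\Vol(L)$. In particular,
    $\Vol(K)\le(k+1)\theta_m(u)$ for $u\ge8$.
\end{prop}
\begin{proof}
    Lemma~\ref{lem:spread}(ii) gives the sufficient condition, and the last
    statement is the case $j=0$. The same lemma shows that $uR\le v$, and hence
    $u^{j+i+1}\Vol(L)R^i\le v^{i+1}$ for $i\ge1$.

    We use downward induction on $j$. If some lattice projection $L'$ of $K$ of
    rank $j+i<m$, $i\ge1$, has $u^{j+i+1}\Vol(L')\le v^{(i)}$, then we apply the
    induction hypothesis to $L'$ and $v^{(i)}$. Assume that there is no such
    $L'$. Every lattice projection of the fiber $K_x$ of rank $i$, $0<i<m-j$, is
    the fiber over $x$ of a lattice projection of $K$ of rank $j+i$. By
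    Lemma~\ref{lem:spread}(i) its normalized volume exceeds $\tau_i(v)$. Now
    Lemma~\ref{lem:spread}(i) and Proposition~\ref{prop:convex} give
    \[
        u^{m+1}\Vol(K) \ \le \ v^{m-j+1}\Vol(K_x) \ \le \
        v^{m-j+1}(k+1)\theta_{m-j}(v). \qedhere
    \]
\end{proof}

Near equality forces a very special narrow direction.

\begin{lem}\label{lem:narrow}
    Let $u\ge16$, $m\ge2$, and $0<\delta\le\frac1{100}$. Let $K\subset\R^m$ be a
    $u$-rational polytope with $k\ge1$ interior lattice points and
    $\Vol(K)>(1-\delta)^{2^m/4}(k+1)\theta_m(u)$. Then $K$ has a lattice
    projection onto an interval $[-b,\frac1n]$, where $0<b\le1$ and $n$ is an
    integer greater than $(1-2\delta)u-3$.
\end{lem}
\begin{proof}
    Put $v=(1-\delta)u^{(1)}$. By~\eqref{eqn:growth},
    $u^{m+1}\Vol(K)>(k+1)(v^{(m-2)})^2$. So by Proposition~\ref{prop:rational},
    every lattice projection of rank $j$, $2\le j<m$, has normalized volume
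    greater than
    \[
        v^{(j-1)}/u^{j+1} \ \ge \ (1-\delta)^{2^{j-1}}\tau_j(u)
        \ \ge \ \tau_j(u/2).
    \]
    Since $\Vol(K)>(k+1)\theta_m(u/2)$, Proposition~\ref{prop:convex} yields a
    projection onto an interval of length less than $\tau_1(u/2)=1+2/u$. This
    interval has an interior integer, and only one because it is $u$-rational.
    So we may write it as $[-b,a]$ with $0<a\le b\le1$. The point $0$ has spread
    $(a+b)/a$, and Proposition~\ref{prop:rational} gives $u^3(1+a)^2/a>v^2$.
    Hence $1/a+3>(1-2\delta)u$. In particular $a<2/u$, so $a$ has numerator $1$.
\end{proof}

\section{The upper bound theorem}\label{sec:ubt}

We first treat polytopes with interior lattice points. Write $S=S_{s,k}$.

\begin{thm}\label{thm:interior}
    Let $s$ be sufficiently large and let $P\subset\R^s$ be a large lattice
    polytope with $k\ge1$ interior lattice points. Then either $P\subseteq S$ up
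    to lattice isomorphism, or $h_i^*(P)<h_i^*(S)$ for all $0<i<s$.
\end{thm}

The proof occupies the next two subsections. Throughout, $o(1)$ refers to
$s\to\infty$ and is uniform in all other parameters.

\subsection{The fiber over the Sylvester simplex}
Let $t\le s-1$ be maximal such that a lattice projection $\pi$ maps $P$
\emph{into} $T_t$. By Theorem~\ref{thm:structure} we have $t\ge5$. Put
\[
    a=a_t,\qquad u=u_{t+1}=a(a-1),\qquad m=s-t.
\]
Use coordinates $(y,w)\in\R^t\times\R^m$ with $\pi(y,w)=y$, and abbreviate
$G(y)=G(y,1)$. The fiber $K$ of $P$ over $\one$ has exactly $k$ interior lattice
points, and Lemma~\ref{lem:spread} gives $\Vol(P)\le u^{m+1}\Vol(K)$. For $S$,
the fiber over $y$ is $G(y)K_S$, where
$\Vol(K_S)=\Vol(S)/u^{m+1}=(k+1)\theta_m(u)$. Hence
\begin{equation}\label{eqn:Klarge}
    \Vol(K)/\Vol(K_S) \ \ge \ \Vol(P)/\Vol(S) \ \ge \ s^{-2s}.
\end{equation}

Let $y$ be a lattice point of $T_t$ other than the $a_je_j$. Then $0\le y_j<a_j$
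for all $j$, and the expansion in the lattice basis of Section~\ref{sec:cayley}
reads
\begin{equation}\label{eqn:expand}
    (y,1) \ = \ G(y)\,(\one,1)-\sum_j\lfloor G(y)/a_j\rfloor\,(a_je_j,1).
\end{equation}
In particular $G(y)\ge1$ and $y_j\le G(y)$. The function $y_j-G(y)$ vanishes at
the interior point $\one$ of $\pi(P)$, so it takes both signs on the vertices of
$\pi(P)$. Thus $\pi(P)$ contains $a_je_j$, as well as a lattice point with
$G(y)\ge a_j$. After a lattice shear, the fiber $K_j$ of $P$ over $a_je_j$
contains $0$ for all $j$. The shears $w\mapsto w+G(y)w_0$ still allow us to
translate $K$ by lattice vectors. By~\eqref{eqn:expand}, the fiber $P_y$
satisfies
\begin{equation}\label{eqn:fibers}
    P_y+\sum_j\lfloor G(y)/a_j\rfloor K_j \ \subseteq \ G(y)K.
\end{equation}
Let $\eta$ be the least number such that $K_j\subseteq\eta(K-K)$ for all $j$.
Then~\eqref{eqn:fibers} shows that $\eta\le2a$.

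Each vertex of $K$ is a convex combination of vertices of $P$ whose images are
affinely independent. So its denominator divides the normalized volume of a
$t$-dimensional lattice simplex in $\pi(P)$. A lattice point of $T_t$ that is
not a vertex has all barycentric coordinates at most $1-1/a$. By Hadamard's
inequality, every lattice simplex properly contained in $T_t$ therefore has
normalized volume at most $u\sqrt{1-1/a}\le u':=(1-\frac1{2a})u$. Thus each
denominator divides $u$ or is at most $u'$, and $K$ is $u'$-rational if
$\pi(P)\neq T_t$. In all cases $\Vol(K)\le\Vol(K_S)$ by
Proposition~\ref{prop:rational}.

Let $\mu$ denote the covering radius. Put $\omega=1$ if $m\ge2$, and
$\omega=1/(k+1)$ if $m=1$.

\begin{prop}\label{prop:gap}
    Suppose that $P$ is not isomorphic to a subpolytope of $S$. Then
    $a\ge1.9^s$, $\mu(K)\le\omega a^{o(1)}$, and
    \[
        \eta \ \ge \ \omega/2 \qquad\text{or}\qquad
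        \Vol(K) \ \le \ \bigl(1-\tfrac1{16a}\bigr)\Vol(K_S).
    \]
\end{prop}
\begin{proof}
    Let $m=1$. We may assume $K\subseteq[0,k+1]$. If all $K_j=\{0\}$,
    then~\eqref{eqn:fibers} gives $P\subseteq S$. So some $K_j$ contains a
    nonzero integer, and $\eta\ge\omega$. Moreover $a=a_{s-1}$, and
    $\mu(K)=1/\Vol(K)\le\omega s^{2s}$ by~\eqref{eqn:Klarge}.

    Let $m\ge2$ and put $\Lambda=\exp(-2^m/(32a))\le1-\frac1{16a}$. We show that
    \begin{equation}\label{eqn:loss}
        \Vol(P) \ \le \ \Lambda\Vol(S),
    \end{equation}
    and that $\eta\ge\frac12$ or $\Vol(K)\le\Lambda\Vol(K_S)$. In view
    of~\eqref{eqn:Klarge} we may assume $\Vol(K)>\Lambda\Vol(K_S)$. By
    Proposition~\ref{prop:rational} and~\eqref{eqn:growth}, $K$ is then not
    $u'$-rational, so $\pi(P)=T_t$. Lemma~\ref{lem:narrow} applies with
    $\delta=\frac1{8a}$. It gives $n>u'$. Since $n$ divides the denominator of a
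    vertex, $n=u$. After translating $K$, we thus have a primitive linear form
    $\xi$ with $\xi(K)\subseteq[0,1+\frac1u]$.

    Let $P^*$ be the image of $P$ under $(y,w)\mapsto(y,\xi(w))$. If $\xi$
    vanished on all $K_j$, then~\eqref{eqn:fibers} would give
    $0\le\xi(w)\le(1+\frac1u)G(y)$ on $P$. This means $P^*\subseteq T_{t+1}$,
    contrary to the maximality of $t$. So some $\xi(K_j)$ has length at least
    $1$, and $\eta\ge\frac12$. Let $f$ be an affine tangent at $\one$ to the
    concave function that gives the lengths of the fibers of $P^*\to T_t$. Then
    $f\ge0$ on $T_t$, some $f(a_je_j)\ge1$, and
    $f(0)+\sum_j\frac u{a_j}f(a_je_j)=uf(\one)\le u+1$. Hence
    \[
        \Vol(P^*) \ \le \ u\Bigl(f(0)+\sum_jf(a_je_j)\Bigr) \ \le \
        u\Bigl(u+2-\frac ua\Bigr) \ \le \ \Bigl(1-\frac1{2a}\Bigr)u^{(1)}.
    \]
    Now~\eqref{eqn:loss} follows from~\eqref{eqn:growth} and
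    Proposition~\ref{prop:rational}, applied to the $1$-rational polytope $P$
    and its projection $P^*$.

    As $P$ is large,~\eqref{eqn:loss} gives $a\ge2^m/s^2$. This implies
    $a\ge1.9^s$ if $t\le\sqrt s$. For $t>\sqrt s$ the same follows from
    $a\ge2^{2^{t-2}}$.

    Finally let $W$ be the lattice width of $K$ and $v=\max(8,u^2W)$. If
    $v\le u^{(1)}$, then Proposition~\ref{prop:rational},~\eqref{eqn:growth},
    and~\eqref{eqn:Klarge} give $(v/u^{(1)})^{2^m/4}\ge s^{-2s}$. So
    $\log(u^{(1)}/v)\le2^{t-s}\,8s\log s=o(\log a)$. In either case
    $W\ge a^{-o(1)}$. The flatness theorem $\mu(K)=O(m^2/W)$ of~\cite{KL}
    finishes the proof.
\end{proof}

\subsection{Comparison of $h^*$-vectors}
We need two standard estimates for a convex body $B\subset\R^m$ with
$\mu=\mu(B)$. Let $B'$ be a translate of $\alpha B$, $\alpha\ge0$.
\begin{itemize}
    \item[(B1)] $B'$ contains at most $(\alpha+\mu)^m\vol(B)$ lattice points. If
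    $\alpha\ge\mu$, its interior contains at least $(\alpha-\mu)^m\vol(B)$.
    \item[(B2)] If $\alpha\ge(m+1)\mu$, then $\conv(B'\cap\Z^m)$ contains a
    translate of $(\alpha-(m+1)\mu)B$.
\end{itemize}
The first holds because $\mu B$ contains a fundamental domain. For the second,
move the centroid of $B$ to the origin, so that $-B\subseteq mB$. Each translate
of $\mu B$ inside $B'$ contains a lattice point, and comparing support functions
gives the claim.

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
    We may assume the conclusions of Proposition~\ref{prop:gap}. Note that
    $(2s)^t=a^{o(1)}$. We will enlarge $P$ to a lattice polytope whose fibers
    are almost homothetic.

    Choose $j$ and $z\in K_j$ on the boundary of $\eta(K-K)$, and put
    \[
        z'=\frac z{4(m+1)a},\qquad \zeta=\frac\eta{4(m+1)a},\qquad
        K'=K\cap(K-z').
    \]
    Every chord of $K$ parallel to $z$ loses at least the fraction $\zeta$ of
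    its length, so $\vol(K')\le(1-\zeta)\vol(K)$. In both cases of
    Proposition~\ref{prop:gap} we obtain
    \begin{equation}\label{eqn:deficit}
        \frac{\vol(K')}{\vol(K_S)} \ \le \ 1-\frac{\eta+\omega}{100\,sa}.
    \end{equation}
    Let $b$ be the centroid of $K$. Since $K-K\subseteq(m+1)(K-b)$, we have
    $K'\supseteq b+(1-(m+1)\zeta)(K-b)$, where $(m+1)\zeta\le\frac12$. Hence
    \[
        K\subseteq K'+(m+1)\zeta(K-b),\qquad K-b\subseteq2(K'-b),\qquad
        \mu(K')\le2\mu(K).
    \]
    We claim that every $(y,w)\in P$ satisfies
    \begin{equation}\label{eqn:envelope}
        w \ \in \ G(y)K'+2(m+1)\eta\,(K'-b).
    \end{equation}
    It suffices to check this for vertices. If $G(y)\ge a$,
    then~\eqref{eqn:fibers} shows that $w$ and $w+G(y)z'$ lie in $G(y)K$, so
    $w\in G(y)K'$. If $1\le G(y)<a$, use $w\in G(y)K$ and $a\zeta\le\eta$. If
    $G(y)=0$, use $w\in\eta(K-K)$.

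    Let $P^+$ be the convex hull of $P$ and $\{0\}\times(uK'\cap\Z^m)$. It also
    satisfies~\eqref{eqn:envelope}. Let $0\le l\le s$, let $y$ be a lattice point
    of $lT_t$, and put $g=G(y,l)$. The fiber of $lP^+$ over $y$ lies in a
    translate of $(g+2l(m+1)\eta)K'$. By (B2) it contains a translate of
    $g(1-(m+1)\mu(K')/u)K'$. By (B1), the number of its lattice points, and the
    number of those in its interior in $\R^m$, differ from $g^m\vol(K')$ by at
    most
    \[
        m\delta(g+\delta)^{m-1}\vol(K'),\qquad\text{where }
        \delta=O\bigl(s^2(\eta+\mu(K))\bigr)\le(\eta+\omega)a^{o(1)}.
    \]
    Both $lT_t$ and the interior of $(l+1)T_t$ have at most $(l+1)^tu$ lattice
    points, and all of these have $g\le lu+1$. Also $m(1+\delta)=o(u)$. So the
    number $E(l)$ of lattice points of $lP^+$ equals $\vol(K')\sum_yg^m$ up to
    an error of at most
    \[
        2^{t+1}m\delta u^m\max(l,1)^s\vol(K').
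    \]
    For $l<s$ the same holds for the number $E^\circ(l+1)$ of interior lattice
    points of $(l+1)P^+$, with $y$ running through the interior of $(l+1)T_t$.

    Fix $0<i<s$ and put $n=\min(i,s-i)$. By the definition of the
    $h^*$-polynomial and by Ehrhart--Macdonald reciprocity,
    \[
        h_n^*=\sum_{l=0}^n(-1)^l\binom{s+1}lE(n-l),\qquad
        h_{s-n}^*=\sum_{l=0}^n(-1)^l\binom{s+1}lE^\circ(n+1-l).
    \]
    As $n\le s/2$, we have $(n-l)^s\le n^se^{-2l}$, and therefore
    \[
        \sum_{l=0}^n\binom{s+1}l\max(n-l,1)^s \ \le \
        (s+2)(1+e^{-2})^{s+1}n^s.
    \]
    So there is a number $H_i$, depending only on $i$, $s$, and $t$, with
    \[
        \Bigl|\frac{h_i^*(P^+)}{\vol(K')}-H_i\Bigr| \ \le \
        (\eta+\omega)\,a^{o(1)}u^m(1+e^{-2})^sn^s.
    \]
    The same estimate holds for $h_i^*(S)/\vol(K_S)$, since
    $\mu(K_S)\le\omega$. On the other hand, Lemma~\ref{lem:lower} gives
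    \[
        \frac{h_i^*(S)}{\vol(K_S)} \ \ge \ a^{-o(1)}u^{m+1}(2/e)^sn^s.
    \]
    Now $\frac e2(1+e^{-2})<1.55<1.9^{0.7}$, while $a\ge1.9^s$ and $u\ge a^2/2$.
    Consequently
    \[
        \frac{h_i^*(P^+)}{\vol(K')} \ \le \
        \bigl(1+(\eta+\omega)a^{-5/4}\bigr)\frac{h_i^*(S)}{\vol(K_S)}.
    \]
    Since $a^{1/4}>100s$, this and~\eqref{eqn:deficit} yield
    $h_i^*(P^+)<h_i^*(S)$. Finally $h_i^*(P)\le h_i^*(P^+)$ by Stanley's
    monotonicity theorem.
\end{proof}

\subsection{Polytopes of arbitrary dimension}

\begin{proof}[Proof of the main theorem]
    The coefficients $h_0^*$ and $h_s^*$ of $P$ and $S$ agree, so let $0<i<s$.
    If $P$ is not large, then $h_i^*(P)\le\Vol(P)<h_i^*(S)$ by
    Lemma~\ref{lem:lower}.

    If $P$ is large, then it projects onto $T_{r,3}$ by
    Theorem~\ref{thm:structure}, and hence onto a unimodular simplex with $r$
    vertices. So $P$ is a Cayley sum of $P_1,\dots,P_r\subset\R^s$. All centers
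    of $P$ have $\lambda=\one$. Thus $M=P_1+\dots+P_r$ has exactly $k$ interior
    lattice points. By Proposition~\ref{prop:mink}, $h_i^*(P)\le h_i^*(M)$ and
    $M$ is large. Theorem~\ref{thm:interior} and monotonicity give
    $h_i^*(M)\le h_i^*(S)$, with strict inequality unless $M\subseteq S$.

    If equality holds for all $i$, then $\Vol(M)\ge\Vol(S)$, and so $M=S$. The
    Minkowski summands of a simplex are points or homothetic copies of it, and
    the edge $[2e_1,3e_2]$ of $S$ is primitive. Hence all $P_i$ but one are
    points, that is, $P$ is an iterated lattice pyramid over $S$. Conversely,
    taking lattice pyramids does not change the $h^*$-polynomial.
\end{proof}

The discrete Hadwiger theorem of~\cite[Theorem~7.1]{JS} states that the
combinatorially positive, lattice-invariant, real-valued valuations on lattice
polytopes in $\R^d$ are the nonnegative combinations of the coefficients $f_j^*$
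of the Ehrhart polynomial in the basis $\binom{n-1}j$. On $d$-dimensional
polytopes we have $f_j^*=\sum_i\binom{d+1-i}{j+1-i}h_i^*$. So all these
valuations have a common maximizer.

\begin{cor}
    Let $d\ge s\ge s_0$ and $k\ge1$. Among the lattice $d$-polytopes of degree
    $s$ with leading coefficient $k$, every combinatorially positive
    lattice-invariant valuation is maximized by the $(d-s)$-fold lattice pyramid
    over $S_{s,k}$.
\end{cor}

The inequalities of the main theorem are trivial for $s=1$, and for $s=2$ they
fail only for $1+7z+z^2$. This suggests the following extension of the
conjecture in~\cite{CCJP}, which our method does not reach for $s<s_0$.

\begin{conj}
    The inequalities $h_i^*(P)\le h_i^*(S_{s,k})$ hold for all lattice polytopes
    $P$ of degree $s\ge3$ with leading coefficient $k$.
\end{conj}

\end{document}
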